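# The sharp algebraic Brascamp–Lieb inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duncan proved a global weighted Brascamp–Lieb inequality for maps with algebraic fibres on a real algebraic variety $M$. Her bound has an unspecified constant and a factor $\deg M$. We prove the optimal form of this inequality. The degree of $M$ appears to the power $1-\sum p_j\le 0$, the weight is the largest possible, and with normalised degrees the best constant is exactly $1$. The main step is a sharp form of Guth's visibility lemma, obtained from a complex Monge–Ampère equation whose measure is supported on the real locus. We also obtain the endpoint multilinear Kakeya inequality with constant $(d!)^{1/(d-1)}$, and a sharp continuous joints inequality.

## 1. Introduction

### Setting

Fix integers $1\le n_j\le d$ and exponents $p_j>0$, for $1\le j\le m$, with $\sum p_jn_j=d$. Put $k_j=d-n_j$ and $P=\sum p_j$. Then
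$$P\ge1,\qquad \sum_j p_jk_j=(P-1)d .$$

A *datum* $L=(L_j)$ is a tuple of linear surjections $L_j:V\to V_j$ between Euclidean spaces of dimensions $d$ and $n_j$. The best constant in $\int\prod(f_j\circ L_j)^{p_j}\le C\prod(\int f_j)^{p_j}$ is denoted $\mathrm{BL}(L)$. Every weight below, including $\mathrm{BL}^{-1}$, is set to zero when some $L_j$ is not surjective.

Let $F\subset\mathbb R^n$ be an embedded $C^1$ submanifold of dimension $k$, not necessarily closed or connected. Let $F_{\mathbb C}\subset\mathbb C^n$ be its Zariski closure. We call $F$ *algebraic* if $F_{\mathbb C}$ has pure dimension $k$, and *irreducible* if $F_{\mathbb C}$ is irreducible. For algebraic $F$, let $\deg F$ be the sum of the degrees of the components of $F_{\mathbb C}$, and put
$$v(F)=\frac{\deg F}{k!}.$$
We set $v(\emptyset)=0$, and $v(F)=\infty$ for other non-algebraic $F$.

Throughout, $M\subset\mathbb R^n$ is algebraic of dimension $d$, and $B_j:M\to M_j$ is a $C^1$ map to a Riemannian manifold of dimension $n_j$. Its regular fibres are
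$$F_j(y)=\{x\in M: B_j(x)=y,\ dB_j(x)\text{ is surjective on }T_xM\}.$$

### Previous results

Suppose that each $B_j$ extends to an open subset of $\mathbb R^n$, and that the fibres of the extension are open subsets of varieties of degree at most $\deg B_j$. Duncan [Du] proved
$$\int_M\prod_j(f_j\circ B_j)^{p_j}\frac{d\mathcal H^d}{\mathrm{BL}(dB)}\le C\,\deg M\prod_j\Big(\deg B_j\int f_j\Big)^{p_j},\tag{1}$$
where $C$ depends in an unspecified way on the dimensions and exponents. Degree must be read here as geometric degree, as in the inequalities of Zhang [Zh] and Zorin-Kranich [ZK] on which her proof rests.

Gressman [Gr1, Gr2] proved extensions on $\mathbb R^d$ to Radon-like operators. He also isolated a continuous form of the underlying visibility lemma [Gr2, Lemma 1]. All these results descend from the topological argument of Guth [Gu] and Carbery–Valdimarsson [CV], and none identifies the constant.

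Sharp constants are known in two neighbouring problems. The local nonlinear inequality holds with constant $(1+\varepsilon)\mathrm{BL}$ [BBBCF]. Yu and Zhao [YZ] found the sharp constant for the discrete joints problem, and the bound $(d!)^{1/(d-1)}$ for discrete multijoints. To my knowledge, neither the optimal constant nor the optimal dependence on $M$ was known for the global inequality.

### New results

A *body* is an origin-symmetric compact convex set with nonempty interior. We write $\pi_T$ for orthogonal projection onto $T$, and $|\pi_TK|$ for volume in $T$, with value $1$ if $T=\{0\}$. Put $J(L_j)=\det(L_jL_j^*)^{1/2}$ and define
$$W(L)=\inf_{K\subset V\text{ a body}}\ |K|^{1-P}\prod_j\big(J(L_j)\,|\pi_{\ker L_j}K|\big)^{p_j}.\tag{2}$$
Lemma 1 shows that $W\ge\mathrm{BL}^{-1}$. Let $\kappa\le1$ be the least number such that $\mathrm{BL}^{-1}\le\kappa W$ for all data with the given dimensions and exponents.

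**Theorem A.** *Let $M$ be irreducible. Let $f_j,v_j:M_j\to[0,\infty)$ be Borel, with $v(F_j(y))\le v_j(y)$ for almost every $y$ and $\int f_jv_j<\infty$. Then*
$$\int_M\prod_j(f_j\circ B_j)^{p_j}\,W(dB)\,d\mathcal H^d\le v(M)^{1-P}\prod_j\Big(\int_{M_j}f_jv_j\Big)^{p_j}.\tag{3}$$
*In particular, if $\deg F_j(y)\le D_j$ for all $y$, then*
$$\int_M\prod_j(f_j\circ B_j)^{p_j}\frac{d\mathcal H^d}{\mathrm{BL}(dB)}\le\frac{\kappa\, C_0}{(\deg M)^{P-1}}\prod_j\Big(D_j\int f_j\Big)^{p_j},\tag{4}$$
*where*
$$C_0=\frac1{d!}\prod_j\Big(\frac{d!}{k_j!}\Big)^{p_j}\le\frac{d^d}{d!}<e^d .$$

No extension of $B_j$ off $M$ is required. When Duncan's extension exists, Bézout's inequality gives $D_j\le\deg M\deg B_j$. Thus (4) implies (1) with $C=\kappa C_0<e^d$; see Section 5. In the examples of Section 6, the right side of (4) stays bounded while that of (1) tends to infinity.

Call a nonnegative function $w$ on data *covariant* if
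$$w\big((A_jL_jA)_j\big)=|\det A|\prod_j|\det A_j|^{p_j}\,w(L)$$
for all linear isomorphisms $A,A_j$. Both $W$ and $\mathrm{BL}^{-1}$ are covariant. For covariant $w$, the measure $w(dB)\,d\mathcal H^d$ is independent of the choice of Riemannian metric on $M$.

**Theorem B.** *Suppose that some datum with the given dimensions and exponents has $\mathrm{BL}<\infty$. Let the ambient dimension, $M$, the maps and the functions vary.*

1. *The constant $1$ in (3) is best possible.*
2. *Let $w$ be covariant and lower semicontinuous. Then (3) holds with $w$ in place of $W$, and a factor $C$ on the right, if and only if $w\le CW$.*
3. *The constant $\kappa C_0$ in (4) is best possible. None of the exponents $1-P$ of $\deg M$ and $p_j$ of $D_j$ can be lowered.*
4. *For the Loomis–Whitney exponents, $\kappa=1$. For the Young exponents $d=2$, $m=3$, $n_j=1$, $p_j=2/3$, one has $\kappa=\sqrt3/2$.*

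Theorem A follows from a sharp visibility lemma.

**Theorem C.** *Let $M$ be irreducible, let $\rho$ be a probability density on $M$, and let $\varepsilon>0$. There is a Borel family of origin-symmetric compact convex sets $K_x\subset T_xM$ such that*
$$\int_M\min\Big(\rho(x),\frac{|K_x|}{v(M)}\Big)\,d\mathcal H^d\ge1-\varepsilon,\tag{5}$$
*and such that every algebraic submanifold $F\subset M$, of any dimension $k$, satisfies*
$$\int_F|\pi_{T_xF}K_x|\,d\mathcal H^k\le v(F).\tag{6}$$

Theorem B concerns the class of all varieties, which is the setting of (1). I do not determine in general the best constant when both $M=\mathbb R^d$ and the exponents are fixed. Section 7 gives sharpness results on $\mathbb R^d$ itself.

**Sources of the method.** The passage from Theorem C to Theorem A follows the scheme of [Gu, CV, Gr2]. The use of Monge–Ampère equations to prove intersection inequalities comes from complex geometry [De2, Po]. For extremal functions of real convex bodies, the Monge–Ampère density was expressed as the volume of a convex set in [BT2, BLMR]. Here we produce such sets for a prescribed density by smoothing in the real directions only.

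## 2. The weight

If $Q$ is a unit cube in $V_j$, then
$$J(L_j)\,|\pi_{\ker L_j}K|=\lim_{t\to\infty}t^{-n_j}|K+tL_j^*Q|.$$
Replacing $(L_j,K)$ by $(L_jA,A^*K)$ therefore multiplies both this quantity and $|K|$ by $|\det A|$. Also $J(A_jL_j)=|\det A_j|J(L_j)$. Hence $W$ is covariant.

Let $b_k$ be the volume of the unit ball of $\mathbb R^k$.

**Lemma 1.** $\ \mathrm{BL}^{-1}\le W\le b_d^{1-P}\prod_jb_{k_j}^{p_j}\cdot\mathrm{BL}^{-1}$.

*Proof.* Lieb's theorem [Li, BCCT] states that
$$\mathrm{BL}(L)^{-2}=\inf_{A_j>0}\frac{\det\sum p_jL_j^*A_jL_j}{\prod(\det A_j)^{p_j}} .$$
For a positive semidefinite $r\times r$ matrix $G$,
$$\log\det G=\inf_{S>0}\,(\operatorname{tr}GS-\log\det S-r).$$
Apply this to the numerator, and use it again to minimise over each $A_j$. Since $\sum p_jn_j=d$, we obtain
$$\mathrm{BL}(L)^{-2}=\inf_{S>0}\frac{\prod\det(L_jSL_j^*)^{p_j}}{\det S}.\tag{7}$$

Put $T_j=\ker L_j$ and $R=S^{-1}$, and let $R_j$ be the compression of $R$ to $T_j$. Jacobi's complementary minor identity gives $\det(L_jSL_j^*)=J(L_j)^2\det R_j/\det R$. Thus
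$$\mathrm{BL}(L)^{-1}=\Gamma\prod_jJ(L_j)^{p_j},\qquad\text{where}\quad\Gamma^2=\inf_{R>0}\frac{\prod(\det R_j)^{p_j}}{(\det R)^{P-1}}.$$
Testing (2) on the image of the unit ball under $R^{1/2}$ gives the upper bound for $W$.

If $P=1$, then all $k_j=0$ and $W=\mathrm{BL}^{-1}$. If $P>1$, the projections $\pi_{T_j}$ with exponents $p_j/(P-1)$ satisfy the scaling condition. By (7), their Brascamp–Lieb constant is $\Gamma^{-1/(P-1)}$. Applying their inequality to the indicators of the sets $\pi_{T_j}K$ gives
$$\Gamma|K|^{P-1}\le\prod_j|\pi_{T_j}K|^{p_j}.$$
This is the lower bound. ∎

## 3. Convex sets from plurisubharmonic functions

We normalise $dd^c=2i\partial\bar\partial$ and write $z=x+iy$. Let $\lambda$ be Lebesgue measure on $\mathbb R^k$, viewed as a measure on $\mathbb C^k$. Let $h_K$ be the support function of $K$. We abbreviate plurisubharmonic to psh, and use four known facts.

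**(P1) Bedford–Taylor calculus** [BT1; De1, Ch. III, §3]. Let $S$ be a closed positive current and let $u_1,\dots,u_q$ be continuous psh functions. The rule $dd^cu\wedge S=dd^c(uS)$ defines a closed positive current $dd^cu_1\wedge\dots\wedge dd^cu_q\wedge S$. It is symmetric and additive in the $u_l$, and weakly continuous under their locally uniform convergence.

The Chern–Levine–Nirenberg inequality bounds its mass on a compact subset $E$ of an open set $U$ by $C_{E,U}\prod\|u_l\|_{L^\infty(U)}$ times the mass of $S$ in $U$. On the regular part of a $k$-dimensional variety $Z$, the measure $(dd^cu)^k\wedge[Z]$ equals $(dd^c(u|_Z))^k$.

**(P2)** If $K\subset\mathbb R^k$ is compact and convex and $\ell$ is linear, then
$$\big(dd^c(\ell(x)+h_K(y))\big)^k=k!\,|K|\,\lambda .$$
Indeed, $(dd^cg(y))^k=k!\det D^2g\,dx\,dy$ for smooth convex $g$. By approximation, the same holds for every convex $g$ with its Alexandrov measure in place of $\det D^2g\,dy$. The Alexandrov measure of $h_K$ is $|K|\delta_0$.

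**(P3) Dinew's inequality** [Di, Theorem 1.3]. Suppose that $\mu$ vanishes on pluripolar sets, and that $u_1,\dots,u_d$ are locally bounded psh functions on a domain in $\mathbb C^d$ with $(dd^cu_l)^d\ge\mu$. Then $dd^cu_1\wedge\dots\wedge dd^cu_d\ge\mu$.

By (P2), $\lambda$ is the Monge–Ampère measure of a continuous psh function, so it vanishes on pluripolar sets [BT1]. Expanding the product shows that the condition $(dd^cu)^d\ge c\lambda$ is preserved by convex combinations.

**(P4) Vu's theorem** [Vu, Theorem 1.1]. Let $(Y,\omega)$ be a connected compact Kähler manifold of dimension $d$. Let $\mu$ be a probability measure with compact support and bounded density on a smooth totally real submanifold of real dimension $d$. Then there is a continuous function $\varphi$ with $\omega+dd^c\varphi\ge0$ and
$$(\omega+dd^c\varphi)^d=\Big(\int_Y\omega^d\Big)\mu .$$

**Definition.** A continuous function $u$ has *slope set* $K$ at a real point $a$ if $K$ is compact and convex and, for some linear $\ell$,
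$$\frac{u(a+rz)-u(a)}r\longrightarrow\ell(x)+h_K(y)\quad\text{locally uniformly as }r\downarrow0.\tag{8}$$

**Lemma 2.**

*(i) Let $\gamma$ be a holomorphic map commuting with conjugation, and let $b$ be real. If $u$ has slope set $K$ at $\gamma(b)$, then $u\circ\gamma$ has slope set $\gamma'(b)^*K$ at $b$.*

*(ii) Let $u$ be continuous and psh on an open subset of $\mathbb C^k$, with slope set $K_a$ at every point $a$ of a Borel set $E\subset\mathbb R^k$. Then, for $a\in E$ and balls in $\mathbb C^k$,*
$$\lim_{r\downarrow0}\frac{(dd^cu)^k(B(a,r))}{\lambda(B(a,r))}=k!\,|K_a| .$$
*Consequently $(dd^cu)^k(E)\ge k!\int_E|K_a|\,da$.*

*Proof.* For (i), substitute $\gamma(b+rz)=\gamma(b)+r(\gamma'(b)z+O(r))$ in (8), noting that $\gamma'(b)$ is a real matrix.

For (ii), let $u_r$ be the left side of (8). Then
$$(dd^cu_r)^k(B(0,1))=r^{-k}(dd^cu)^k(B(a,r)).$$
By (P1) and (P2), $(dd^cu_r)^k$ converges weakly to $k!|K_a|\lambda$, which gives no mass to the unit sphere. This proves the limit formula. The last assertion follows from the differentiation theorem for Radon measures [Ma, Theorem 2.12]. ∎

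**Lemma 3.** *Let $U'\Subset U\subset\mathbb C^d$ be conjugation-invariant open sets. Let $u$ be continuous and psh on $U$, with $u(\bar z)=u(z)$ and $(dd^cu)^d\ge d!\,c\lambda$ for a constant $c\ge0$. Put*
$$u^\delta(z)=\int_{\mathbb R^d}u(z-s)\psi_\delta(s)\,ds,$$
*where $\psi_\delta$ is a smooth probability density supported in $\{|s|\le\delta\}$.*

*Then $u^\delta\to u$ uniformly on $U'$. For small $\delta$, the function $u^\delta$ is continuous and psh on $U'$. At every real point of $U'$ it has an origin-symmetric slope set of volume at least $c$, and this set is a Borel function of the point.*

*Proof.* Uniform convergence follows from continuity of $u$. On $U'$, the function $u^\delta$ is a uniform limit of convex combinations of real translates of $u$. It is therefore continuous and psh. Since $\lambda$ is invariant under real translations, (P3) and (P1) give
$$(dd^cu^\delta)^d\ge d!\,c\lambda.\tag{9}$$

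All $x$-derivatives of $u^\delta$ exist and are jointly continuous in $(x,y)$. For each real vector $e$, plurisubharmonicity gives
$$(e\cdot\nabla_x)^2u^\delta+(e\cdot\nabla_y)^2u^\delta\ge0$$
in the sense of distributions. Fix a real point $a$. Since $D_x^2u^\delta$ is bounded near $a$, the continuous function $u^\delta+C|y|^2$ is convex in $y$ near $a$ for large $C$.

In particular, $g(y)=u^\delta(a+iy)+C|y|^2$ is convex and even near $0$. Its subdifferential $K_a=\partial g(0)$ is compact, convex and symmetric. Moreover $(g(ry)-g(0))/r\to h_{K_a}(y)$ locally uniformly. Continuity of $\nabla_xu^\delta$ gives
$$u^\delta(a+rx+iry)-u^\delta(a+iry)=r\,\nabla_xu^\delta(a)\cdot x+o(r),$$
also locally uniformly. Thus $K_a$ is the slope set at $a$.

Lemma 2(ii) and (9) give $|K_a|\ge c$. Finally, for each $y$, the function $a\mapsto h_{K_a}(y)$ is a pointwise limit of continuous functions, so $a\mapsto K_a$ is Borel. ∎

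## 4. Proof of Theorem C

For algebraic $F$ of dimension $k$, let $F^\circ$ be the set of points of $F$ that are regular points of $F_{\mathbb C}$. Its complement in $F$ is $\mathcal H^k$-null. Near each point of $F^\circ$, the variety $F_{\mathbb C}$ has a holomorphic chart commuting with conjugation, which we call a *real chart*. By invariance of domain, $F$ coincides locally with the real points of such a chart.

Let $X^\circ$ be the regular locus of $M_{\mathbb C}$. We first compactify it smoothly without increasing any degree.

**Lemma 4.** *There is a connected projective manifold $Y$ that contains $X^\circ$ as a Zariski open subset, and on which conjugation extends to an antiholomorphic involution $\tau$. For every $\eta>0$, it has a Kähler form $\omega$ such that $\tau^*\omega=-\omega$ and*
$$\int_Y\omega^d\ge(1-\eta)\deg M,\qquad\int_{\widetilde Z}\omega^k\le\deg Z .$$
*Here $Z\subset M_{\mathbb C}$ is any irreducible subvariety of dimension $k\ge1$ meeting $X^\circ$, and $\widetilde Z$ is the closure of $Z\cap X^\circ$ in $Y$.*

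*Proof.* Let $X\subset\mathbb P^n$ be the projective closure of $M_{\mathbb C}$. By Hironaka's theorem [Hi], there is a projective resolution $\beta:Y\to X$, defined over $\mathbb R$, that is an isomorphism over $X^\circ$. Let $H$ be the pullback of the hyperplane class, and let $A$ be a very ample divisor on $Y$ defined over $\mathbb R$.

By Serre's theorem, the coherent sheaf $\beta_*\mathcal O(-A)\otimes\mathcal O(a)$ is globally generated for some integer $a>0$. By the projection formula, $aH-A$ has no base point in $X^\circ$. For $t>0$ put
$$H_t=\frac{H+tA}{1+ta},\qquad\text{so that}\qquad H-H_t=\frac{t}{1+ta}(aH-A).$$

Some section of $aH-A$ does not vanish identically on $\widetilde Z$. So $(aH-A)\cdot\widetilde Z$ is represented by an effective cycle. Since $H$ and $H_t$ are nef,
$$(H^k-H_t^k)\cdot\widetilde Z=\sum_{l=0}^{k-1}H^lH_t^{k-1-l}(H-H_t)\cdot\widetilde Z\ge0 .$$
Also $H^k\cdot\widetilde Z=\deg Z$, and $H_t^d\to\deg M$ as $t\to0$.

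Represent $H$ and $A$ by pullbacks of Fubini–Study forms under maps defined over $\mathbb R$. For small $t$, the resulting representative $\omega$ of $H_t$ has the required properties. ∎

Fix a small $\eta>0$, take $\omega$ from Lemma 4, and put $\Omega=\int_Y\omega^d$.

**Step 1: approximating the density.** Choose finitely many disjoint sets $Q_\alpha\subset M^\circ$, each a closed cube in a real chart, and a probability measure
$$\mu=\sum_\alpha c_\alpha\lambda|_{Q_\alpha}=\rho_1\mathcal H^d\qquad\text{with}\qquad\|\rho-\rho_1\|_{L^1}\le\eta .$$
Here $\lambda$ is taken in the respective chart. Such a choice is possible because step functions are dense in $L^1$.

For small $r$, the sets $U_\alpha=\operatorname{int}Q_\alpha+i(-r,r)^d$ lie in their charts and are disjoint in $Y$. Choose compact sets $E_\alpha\subset\operatorname{int}Q_\alpha$ whose union $E$ has $\mu(E)\ge1-\eta$. Choose conjugation-invariant open sets $U'_\alpha$ with $E_\alpha\subset U'_\alpha\Subset U_\alpha$. Finally, choose $\chi_\alpha\in C_c^\infty(U_\alpha')$ with $0\le\chi_\alpha\le1$ and $\chi_\alpha=1$ on $E_\alpha$.

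**Step 2: the potential.** By (P4), solve $(\omega+dd^c\varphi)^d=\Omega\mu$ with $\varphi$ continuous. Since $\tau^*\omega=-\omega$ and $\tau$ fixes the support of $\mu$ pointwise, $\varphi\circ\tau$ is also a solution. Put
$$\theta=\omega+\tfrac12dd^c(\varphi+\varphi\circ\tau)\ge0 .$$

On $U_\alpha$, the form $\omega$ has a smooth potential, which we make conjugation-invariant by averaging. Thus $\theta=dd^cu_\alpha$ on $U_\alpha$, where $u_\alpha$ is continuous, psh and conjugation-invariant. By (P3),
$$(dd^cu_\alpha)^d\ge\Omega c_\alpha\lambda .$$

**Step 3: the convex sets.** Apply Lemma 3 to each $u_\alpha$. Let $\Psi_\alpha$ be the parametrisation of $X^\circ$ given by the chart. For $x=\Psi_\alpha(a)\in E_\alpha$, define $K_x^\delta\subset T_xM$ by requiring that $\Psi_\alpha'(a)^*K_x^\delta$ be the slope set of $u_\alpha^\delta$ at $a$. Put $K_x^\delta=\{0\}$ for $x\notin E$.

Since $\rho_1(x)=c_\alpha/|\det\Psi_\alpha'(a)|$, Lemma 3 gives
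$$|K_x^\delta|\ge\frac{\Omega}{d!}\rho_1(x)\ge(1-\eta)\,v(M)\rho_1(x)\qquad(x\in E).\tag{10}$$

**Step 4: subvarieties.** Let $F\subset M$ be algebraic of dimension $k\ge1$. Let $S$ be the sum of the integration currents $[\widetilde Z]$ over the components $Z$ of $F_{\mathbb C}$ that meet $X^\circ$. By Stokes' theorem and Lemma 4,
$$\int_Y\theta^k\wedge S=\int_Y\omega^k\wedge S\le\deg F.\tag{11}$$

Let $\gamma$ parametrise $F_{\mathbb C}$ by a real chart, with $\gamma(b)=x\in F^\circ\cap E_\alpha$. By Lemma 2(i), $u_\alpha^\delta\circ\gamma$ has slope set $\gamma'(b)^*K_x^\delta$ at $b$. The volume of this set is $|\pi_{T_xF}K_x^\delta|$ times the Jacobian of $\gamma|_{\mathbb R^k}$ at $b$. Split $F^\circ\cap E$ into countably many Borel pieces lying in such charts. Lemma 2(ii) then gives
$$k!\int_F|\pi_{T_xF}K_x^\delta|\,d\mathcal H^k\le\sum_\alpha\int\chi_\alpha\,(dd^cu_\alpha^\delta)^k\wedge S.\tag{12}$$

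We now remove the smoothing, uniformly in $F$. Dropping the index $\alpha$, (P1) gives
$$\int\chi\big[(dd^cu^\delta)^k-(dd^cu)^k\big]\wedge S=\sum_{l=0}^{k-1}\int(u^\delta-u)\,dd^c\chi\wedge(dd^cu^\delta)^l\wedge(dd^cu)^{k-1-l}\wedge S .$$
The functions $u^\delta$ are uniformly bounded on $U'$. The mass of $S$ in $U'$ is at most a fixed multiple of $\int_Y\omega^k\wedge S$. By the Chern–Levine–Nirenberg inequality and (11), the right side is therefore at most
$$C\,\|u^\delta-u\|_{L^\infty(U')}\deg F,$$
with $C$ independent of $F$ and $\delta$.

Choose $\delta$ so small that these errors sum to at most $\eta\deg F$, for all $F$ and all $k$. Since $\sum\chi_\alpha\le1$, (11) and (12) yield
$$\int_F|\pi_{T_xF}K_x^\delta|\,d\mathcal H^k\le(1+\eta)\,v(F).$$

Set $K_x=(1+\eta)^{-1}K_x^\delta$. Then (6) holds for $k\ge1$. For $k=0$, both sides of (6) equal $\#F$. By (10), the integral in (5) is at least
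$$\frac{1-\eta}{(1+\eta)^d}\int_E\min(\rho,\rho_1)\,d\mathcal H^d\ge\frac{(1-\eta)(1-2\eta)}{(1+\eta)^d}.$$
This exceeds $1-\varepsilon$ for small $\eta$. ∎

## 5. Proof of Theorem A and consequences

We prove a stronger form that allows several maps for each index $j$.

**Theorem 5.** *Let $M$ be irreducible. For each $j$ and each $a$ in a finite set $\mathcal A_j$, let $B_a,f_a,v_a$ be as in Theorem A, with target dimension $n_j$. Put*
$$S_j(x,K)=\sum_{a\in\mathcal A_j}f_a(B_a(x))\,J(dB_a(x))\,|\pi_{\ker dB_a(x)}K|$$
*and*
$$G(x)=\inf_{K\subset T_xM\text{ a body}}|K|^{1-P}\prod_jS_j(x,K)^{p_j}.$$
*Then*
$$\int_MG\,d\mathcal H^d\le v(M)^{1-P}\prod_j\Big(\sum_{a\in\mathcal A_j}\int f_av_a\Big)^{p_j}.$$

*Proof.* The function $G$ is Borel, since in a local frame the infimum can be taken over a countable dense family of bodies. We may assume $\int G>0$. Let $0\le G_0\le G$ be Borel with $0<I:=\int G_0<\infty$.

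Apply Theorem C to $\rho=G_0/I$, and put $\rho'=\min(\rho,|K_x|/v(M))$. Where $\rho'>0$, the set $K_x$ is a body, so
$$I\,v(M)^{P-1}(\rho')^P\le G\,|K_x|^{P-1}\le\prod_jS_j(x,K_x)^{p_j}.$$
Take $P$-th roots and integrate. By (5) and Hölder's inequality,
$$(1-\varepsilon)^PI\,v(M)^{P-1}\le\prod_j\Big(\int_MS_j(x,K_x)\,d\mathcal H^d\Big)^{p_j}.$$
The coarea formula and (6) give
$$\int_MS_j(x,K_x)\,d\mathcal H^d=\sum_{a\in\mathcal A_j}\int f_a(y)\int_{F_a(y)}|\pi_{T_xF_a(y)}K_x|\,d\mathcal H^{k_j}\,dy\le\sum_{a\in\mathcal A_j}\int f_av_a .$$
Let $\varepsilon\to0$, and then let $G_0$ increase to $G$. ∎

When each $\mathcal A_j$ has one element, $G$ is the integrand of (3). Inequality (4) follows by taking $v_j=D_j/k_j!$. The bound on $C_0$ follows from $d!/k_j!\le d^{n_j}$. This proves Theorem A.

**Recovering (1).** In Duncan's setting, $F_j(y)$ is a transversal intersection of $M$ with a smooth fibre $\widetilde F$ of the extension. Both are smooth open pieces of real varieties, hence real analytic. We claim that $\deg F_j(y)\le\deg M\deg\widetilde F$.

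Let $\Lambda$ be a generic complex affine subspace of codimension $k_j$. On the product of the normalisations of $M_{\mathbb C}$ and $\widetilde F_{\mathbb C}$, the equations $x=x'\in\Lambda$ have at least $\deg F_j(y)$ isolated solutions, by transversality. These persist under a small generic translation of $\widetilde F_{\mathbb C}$. Bézout's inequality then proves the claim.

Thus (4) gives (1) with $C=\kappa C_0$ for irreducible $M$. Summing over irreducible components gives it for general $M$.

The freedom to choose the embedding of $M$ also improves the bound for polynomial maps on $\mathbb R^d$.

**Corollary 6.** *Let $B_j:\mathbb R^d\to\mathbb R^{n_j}$ be polynomial maps whose monomials all have exponents in a $d$-dimensional lattice polytope $\Delta\ni0$. Then*
$$\int_{\mathbb R^d}\prod_j(f_j\circ B_j)^{p_j}\,W(dB)\,dx\le d!\,|\Delta|\,C_0\prod_j\Big(\int f_j\Big)^{p_j}.$$

For example, suppose the maps have degree $D$ in one variable and bounded degree in the others. The constant is then $O(D)$, whereas the bound by total degrees is $O(D^d)$.

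*Proof.* We use the Bernstein–Kushnirenko theorem [Be]. It states that $d$ Laurent polynomials have at most $d!$ times the mixed volume of their Newton polytopes isolated common zeros in $(\mathbb C^*)^d$, with equality for generic coefficients.

Take $N$ so large that $N\Delta$ contains a lattice translate of the standard simplex. Embed $(\mathbb R\setminus\{0\})^d$ by the monomials with exponents in $N\Delta$. The image $M$ is irreducible, and the theorem gives
$$v(M)=N^d|\Delta|,\qquad\deg F_j(y)\le d!\,N^{k_j}|\Delta|.$$
Apply (3). The powers of $N$ cancel because $\sum p_jk_j=(P-1)d$. ∎

For the next result, let $d\ge2$. To each index $a$ attach a unit vector $e_a\in\mathbb R^d$ and a nonnegative $f_a\in L^1(e_a^\perp)$, and put $g_a=f_a\circ\pi_{e_a^\perp}$. Indicators of tubes are examples of such $g_a$.

**Corollary 7.** *For finite index sets $\mathcal A_1,\dots,\mathcal A_d$ and $\mathcal A$,*
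$$\int_{\mathbb R^d}\Big(\sum_{a_1\in\mathcal A_1,\dots,a_d\in\mathcal A_d}|e_{a_1}\wedge\dots\wedge e_{a_d}|\prod_jg_{a_j}\Big)^{\frac1{d-1}}\le\Big(d!\prod_j\sum_{a\in\mathcal A_j}\|f_a\|_1\Big)^{\frac1{d-1}},\tag{13}$$
$$\int_{\mathbb R^d}\max_{a_1,\dots,a_d\in\mathcal A}\Big(|e_{a_1}\wedge\dots\wedge e_{a_d}|\prod_jg_{a_j}\Big)^{\frac1{d-1}}\le\frac{((d-1)!)^{\frac1{d-1}}}d\Big(\sum_{a\in\mathcal A}\|f_a\|_1\Big)^{\frac d{d-1}}.\tag{14}$$
*The constant in (14) is best possible.*

Inequality (13) is the endpoint multilinear Kakeya inequality of [Gu, CV] with an explicit constant. Both constants agree with the discrete ones in [YZ].

*Proof.* Apply Theorem 5 with $v(M)=1/d!$, $v_a=1$ and $p_j=1/(d-1)$. Enclosing $K$ in a parallelepiped shows that
$$|K|\,|e_{a_1}\wedge\dots\wedge e_{a_d}|\le\prod_j|\pi_{\mathbb Re_{a_j}}K|.$$
Expanding $\prod_jS_j$ now gives (13).

For (14), take every $\mathcal A_j=\mathcal A$. By the arithmetic–geometric mean inequality, $S_1^d$ is at least $d^d$ times the product of any $d$ distinct terms of $S_1$. This gives the constant $(d!/d^d)^{1/(d-1)}$, which is the one stated.

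For sharpness we thicken the usual joints example. Take $N$ generic affine functions $\ell_i$ and a small $\epsilon>0$. For each $(d-1)$-set $a\subset\{1,\dots,N\}$, let
$$g_a=\Big|\bigwedge_{i\in a}\nabla\ell_i\Big|\cdot\mathbf 1\{|\ell_i|<\epsilon/2\text{ for all }i\in a\}.$$
Then $\|f_a\|_1=\epsilon^{d-1}$.

For $d$-sets $I$, the cells $Q_I=\{|\ell_i|<\epsilon/2\text{ for all }i\in I\}$ are disjoint. With $\delta_I=|\det(\nabla\ell_i)_{i\in I}|$, they have volume $\epsilon^d/\delta_I$. The formula for the determinant of an adjugate shows that the integrand of (14) is at least $\delta_I$ on $Q_I$. So the best constant is at least
$$\binom Nd\binom N{d-1}^{-d/(d-1)},$$
which tends to the stated value as $N\to\infty$. ∎

## 6. Proof of Theorem B

**The examples.** Let $L_j$ be integer matrices with $L_j\mathbb Z^d=\mathbb Z^{n_j}$. They induce maps $B_j:\mathbb T^d\to\mathbb T^{n_j}$, where $\mathbb T=\mathbb R/\mathbb Z$. Let $K$ be a symmetric lattice polytope containing the standard basis vectors. Embed $\mathbb T^d$ by
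$$t\longmapsto\big(\cos2\pi a\cdot t,\ \sin2\pi a\cdot t\big)_{a\in K\cap\mathbb Z^d},$$
and call the image $M$.

This embedding extends to an injective morphism on $(\mathbb C^*)^d$. Affine functions pull back to precisely the Laurent polynomials with exponents in $K$. Hence $M$ is irreducible, and the Bernstein–Kushnirenko theorem gives $v(M)=|K|$.

Let the columns of $E_j$ be a basis of the lattice $\Lambda_j=\ker L_j\cap\mathbb Z^d$. Each fibre of $B_j$ is a translate of the torus $\ker L_j/\Lambda_j$. This torus has volume $J(L_j)$, by the coarea formula on the flat torus $\mathbb T^d$. On a fibre, affine functions pull back to Laurent polynomials with exponents in $E_j^*K$. Therefore
$$v(F_j(y))\le|E_j^*K|=J(L_j)\,|\pi_{\ker L_j}K| .$$

Suppose that (3) holds with a covariant weight $w$ and a factor $C$, even just for constant $v_j$. Take $f_j=1$ and compute the left side in the flat metric. We get
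$$w(L)\le C\,|K|^{1-P}\prod_j\big(J(L_j)\,|\pi_{\ker L_j}K|\big)^{p_j}.\tag{15}$$
The right side is continuous and dilation-invariant in $K$. So (15) holds for every body. Changing bases in the targets extends it to every rational datum $L$.

**Part 2.** For fixed $K$, the right side of (15) is continuous in $L$. If $w$ is lower semicontinuous, (15) therefore holds for all data, so $w\le CW$. The converse follows from Theorem A.

**Part 1.** The function $\mathrm{BL}^{-1}$ is continuous [BBCF], so it is positive at some rational datum $L$. Then $0<W(L)<\infty$. Taking $w=W$ in (15) gives $W(L)\le CW(L)$, so $C\ge1$.

**Part 3.** The argument for part 2 with $w=\mathrm{BL}^{-1}$ gives the best constant. For the exponents, fix one of the examples above with $\mathrm{BL}(L)<\infty$, and take $D_j=k_j!\,|E_j^*K|$. Replacing $K$ by $NK$ leaves both sides of (4) unchanged while $\deg M\to\infty$. Replacing $B_j$ by $NB_j$ multiplies $D_j$ by $N^{n_j}$, and both sides by $N^{n_jp_j}$. So no exponent can be lowered.

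**Part 4.** For the Loomis–Whitney projections, $\mathrm{BL}=1$, and the unit cube shows that $W\le1$. Hence $\kappa=1$.

A Young datum with finite constant has three distinct kernels. By covariance, we may take its maps to be orthogonal projections whose kernels are spanned by unit vectors with $e_1+e_2+e_3=0$. This datum is geometric, so $\mathrm{BL}=1$ [BCCT].

Let a body $K$ have widths $a,b,c$ in these three directions. They satisfy the triangle inequalities. The three supporting strips intersect in a hexagon containing $K$, so
$$|K|\le\frac{2ab+2bc+2ca-a^2-b^2-c^2}{2\sqrt3}\le\frac{\sqrt3}2(abc)^{2/3}.$$
For the last step, put $(r,s,t)=(a^{2/3},b^{2/3},c^{2/3})$. Schur's inequality gives
$$r^3+s^3+t^3+3rst\ge\sum_{\rm cyc}rs(r+s)\ge2\sum_{\rm cyc}(rs)^{3/2}.$$
Equality holds throughout for the regular hexagon. Thus $W=2/\sqrt3$ and $\kappa=\sqrt3/2$. ∎

## 7. Sharpness on Euclidean space

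Let $M$ be open in $\mathbb R^d$, with $d\ge2$. Suppose that all $n_j=d-1$ and that every fibre lies in a line. Then $P=d/(d-1)$, and Theorem A reads
$$\int_M\prod_j(f_j\circ B_j)^{p_j}\,W(dB)\,dx\le(d!)^{1/(d-1)}\prod_j\Big(\int f_j\Big)^{p_j}.\tag{16}$$

**Proposition 8.** *Consider constants valid for all $m$ and all exponents in this setting.*

*(a) For odd $d$, the constant in (16) is best possible.*

*(b) For every $d$, it is best possible up to an absolute factor, even with the smaller weight $\mathrm{BL}^{-1}$.*

*Proof of (a).* Give $\mathbb R^d\subset\mathbb{RP}^d$ the round metric. Its volume $s=(d+1)b_{d+1}/2$ satisfies $sb_d=(2\pi)^d/d!$.

An orthogonal complex structure $I$ on $\mathbb R^{d+1}$ defines a Hopf fibration of $\mathbb{RP}^d$. This is a Riemannian submersion whose fibres are projective lines of length $\pi$, with direction $Ix$ at $x$. Its base has volume $s/\pi$.

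Choose a sequence $I_1,I_2,\dots$ equidistributed for the $O(d+1)$-invariant measure on complex structures. For each unit vector $x$, the vectors $e_j=I_jx$ are then equidistributed in the unit sphere of $x^\perp$. Use the first $m$ fibrations, with $p_j=P/m$ and $f_j=1$. The weight $W_m$ satisfies
$$W_m(x)^{d-1}=\frac{2^d}{b_d}\exp\Big(d\inf_{|K|=b_d}A_m(K)\Big),\qquad A_m(K)=\frac1m\sum_{j\le m}\log h_K(e_j).$$

We claim that $\liminf_m\inf_KA_m(K)\ge0$. Let $K$ have volume $b_d$ and circumradius $R\ge1$. Then $h_K\ge c_dR^{1-d}$ on the sphere, and $h_K(e)\ge R|e\cdot\xi|$ for some unit vector $\xi$. Fix $t>0$ so small that, for all large $m$ and all $\xi$, at most $m/(2d)$ of the first $m$ vectors satisfy $|e_j\cdot\xi|<t$. It follows that
$$A_m(K)\ge\tfrac12\log R-C.$$

So it suffices to consider bounded $R$. In that range the functions $\log h_K$ are uniformly bounded and equicontinuous. Hence $A_m(K)$ converges uniformly to the spherical mean of $\log h_K$. By Jensen's inequality and the Blaschke–Santaló inequality $|K||K^\circ|\le b_d^2$,
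$$\int\log h_K\ge-\frac1d\log\int h_K^{-d}=-\frac1d\log\frac{|K^\circ|}{b_d}\ge0 .$$
This proves the claim.

By Fatou's lemma, any admissible constant is at least
$$s\Big(\frac{2^d}{b_d}\Big)^{1/(d-1)}\Big(\frac s\pi\Big)^{-d/(d-1)}=(d!)^{1/(d-1)}.$$

*Proof of (b).* Pikhurko [Pi] proved that there is an absolute constant $c_0\ge1$ with the following property. For every $d\ge2$ and all large $N$, there is a family $\mathcal G$ of at most $\frac{c_0}d\binom N{d-1}$ subsets of $\{1,\dots,N\}$, each of size $d-1$, such that every $d$-set $I$ contains a member $g(I)\in\mathcal G$.

Let $M$ be the union of the cells $Q_I$ from the proof of Corollary 7. For each permutation $\sigma$ of $\{1,\dots,N\}$, put $g_\sigma(I)=\sigma g(\sigma^{-1}I)$ and $p_\sigma=P/N!$. Define
$$B_\sigma:M\to\sigma\mathcal G\times(-\epsilon/2,\epsilon/2)^{d-1},\qquad B_\sigma(x)=\big(g_\sigma(I),(\ell_i(x))_{i\in g_\sigma(I)}\big)\quad(x\in Q_I).$$
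Each fibre lies in a line.

For fixed $I$, symmetry under the stabiliser of $I$ shows that $g_\sigma(I)$ takes each of its $d$ possible values equally often. In the coordinates $(\ell_i)_{i\in I}$, the datum on $Q_I$ is therefore the Loomis–Whitney datum with repeated maps, and $\mathrm{BL}=1$. Taking $f_\sigma=1$ shows that any admissible constant is at least
$$\binom Nd(\#\mathcal G)^{-P}\ge(1-o(1))\,c_0^{-2}\,(d!)^{1/(d-1)}\qquad(N\to\infty).\qquad∎$$

For fixed exponents on $\mathbb R^d$ a gap remains. Take $d=m=3$ and $p_j=1/2$. The three quaternionic Hopf fibrations of $\mathbb{RP}^3$ have orthogonal fibres and give the ratio $\pi^2/\pi^{3/2}$. So in this case the best constant in (16), for either weight, lies between $\sqrt\pi$ and $\sqrt6$.
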